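\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[arrow,matrix]{xy}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\JD}{\mathbf{D}}
\newcommand{\JE}{\mathbf{E}}
\newcommand{\JH}{\mathbf{H}}
\newcommand{\JK}{\mathbf{K}}
\newcommand{\JT}{\mathbf{T}}
\newcommand{\JTC}{\mathbf{TC}}
\newcommand{\JTHH}{\mathbf{THH}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\uE}{\underline{E}}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\pc}{^{\wedge}_p}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\trc}{trc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
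\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Detecting $K$-theory of group rings by $p$-adic traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We enlarge the part of the rationalized $K$-theory of a group ring which is known to be
detected by traces. For an arbitrary group we detect the contribution of $K_1$ of its finite
subgroups, and over $\IZ$ also that of $K_{-1}$, on all homology classes of centralizers that
are seen by integral cohomology. In particular, the Whitehead groups of the finite subgroups
of any group inject rationally into its Whitehead group. For every group, the $K(1)$-localized
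assembly map with $p$-adic or complex coefficients is split injective. As a consequence, the
$K$-theoretic Novikov Conjecture with coefficient ring $\IQ$ holds for groups with a finite
classifying space.

\smallskip\noindent
Key words: Farrell-Jones assembly map, cyclotomic trace, Whitehead group.\\
Mathematics Subject Classification 2020: 19D50, 19D55, 19B28.
\end{abstract}

\maketitle

\setcounter{section}{-1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and statement of results}

Let $G$ be a group and $R$ a ring. We study the part of $K_n(RG)\otimes\IQ$ that comes from
the finite subgroups of $G$. Throughout, $K$-theory is non-connective.

\begin{notation}
We fix one representative $C$ in each conjugacy class of finite cyclic subgroups of $G$; sums
over $C$ run over these. Let $Z_GC$ be the centralizer and $W_GC=N_GC/Z_GC$ the Weyl group,
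which is finite. Let $\theta_C$ be the idempotent in the rational Burnside ring of $C$ whose
mark is $1$ at $C$ and $0$ at all proper subgroups. Put
\[
A_{C,s,t}(R)=\Big(H_s(BZ_GC;\IQ)\otimes\theta_C\big(K_t(RC)\otimes\IQ\big)\Big)^{W_GC},
\quad
A_n(R)=\bigoplus_C\bigoplus_{s+t=n}A_{C,s,t}(R).
\]
\end{notation}

L\"uck's Chern character \cite{L} identifies $A_n(R)$ with $H_n^G(\uE G;\JK R)\otimes\IQ$,
where $\uE G$ is the classifying space for proper actions. The assembly map becomes a
homomorphism
\[
\alpha_n\colon A_n(R)\to K_n(RG)\otimes\IQ .
\]
For regular $R$ this is the rationalized Farrell-Jones assembly map \cite{LS}, which is
conjectured to be bijective.

\begin{question}
On which summands can one prove that $\alpha_n$ is injective, if nothing is known about the
geometry of $G$?
\end{question}

L\"uck and Reich \cite[Theorem~0.4]{LR} treat the summands with $t=0$, for all groups and
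three classes of rings, by means of the Dennis trace. B\"okstedt, Hsiang and Madsen \cite{BHM}
treat $R=\IZ$ and $C=1$ if all $H_s(BG;\IZ)$ are finitely generated. The strongest result we
know is due to L\"uck, Reich, Rognes and Varisco \cite{LRRV1}. It covers $R=\IZ$ and
$t\geq 0$. It assumes that the integral homology of the centralizers is almost finitely
generated in degrees up to $n+1$, and for $t\geq2$ it needs a number theoretic hypothesis. For
number fields, Corti\~nas and Tartaglia \cite{CT} derive injectivity from an isomorphism
conjecture with trace class operators as coefficients.

Instead of imposing a finiteness condition, we single out a subspace of each summand. Let
$N_s\subseteq H_s(BZ_GC;\IQ)$ consist of the classes on which every element of
$H^s(BZ_GC;\IZ)$ vanishes. Choose a $W_GC$-invariant complement $V_s$ of $N_s$, and put
\[
\overline{A}_{C,s,t}(R)=\Big(V_s\otimes\theta_C\big(K_t(RC)\otimes\IQ\big)\Big)^{W_GC}
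\subseteq A_{C,s,t}(R).
\]
We have $\overline{A}_{C,s,t}=A_{C,s,t}$ whenever $H_s(BZ_GC;\IZ)$ modulo torsion is free, of
any rank. This always holds for $s=0$.

\begin{theorem}[Main Detection Result]\label{the:main}
\mbox{}\\
Let $G$ be any group, and let $R$ be
\begin{enumerate}
\item a finite dimensional semisimple algebra over a field of characteristic zero, or
\item a commutative complete local domain of characteristic zero, or
\item a Dedekind domain whose quotient field is a number field.
\end{enumerate}
Then for every $n$ the map $\alpha_n$ is injective on
$\bigoplus_C\big(A_{C,n,0}(R)\oplus\overline{A}_{C,n-1,1}(R)\big)$.
\end{theorem}

The injection of \cite[Theorem~0.4]{LR} is the restriction to the summands $A_{C,n,0}$. There,
in case (iii), the orders of the groups $C$ are assumed to be invertible.

For $t\geq2$ we need $p$-adic regulators. Write $K_t(-;\IZ_p)$ for the homotopy groups of
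$p$-completed $K$-theory. For a number field $E$ and an integer $N\geq1$, we say that
$\Reg(E,t,N)$ holds if
\[
K_t(E)\otimes\IQ\to\prod_{p\nmid N}\big(K_t(E\otimes\IQ_p;\IZ_p)\otimes\IQ\big)
\]
is injective. For $E=\IQ(\zeta_c)$, $t\geq 2$ and $N=1$ this is Assumption [B] of \cite{LRRV1}
in degree $t$. (The position of $\otimes\IQ$ is immaterial, since almost all factors are
torsion-free.) That assumption is a weak form of the Leopoldt-Schneider Conjecture, and for
fixed $c$ it is known for all but finitely many $t$, see \cite{LRRV1}.

\begin{theorem}[Detection Result for integral coefficients]\label{the:Z}
\mbox{}\\
Let $G$ be any group and $R=\IZ[1/N]$ with $N\geq1$. Then $\alpha_n$ is injective on the
direct sum of
\begin{enumerate}
\item all $A_{C,n,0}(R)$,
\item all $\overline{A}_{C,n-t,t}(R)$ with $t=1$ or $t=-1$, and
\item all $\overline{A}_{C,n-t,t}(R)$ with $t\geq2$ for which $\Reg(\IQ(\zeta_{|C|}),t,N)$ holds.
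\end{enumerate}
\end{theorem}

The summands with $t\leq-2$ are zero. For $N=1$ the theorem contains the Main Theorem and the
Main Technical Theorem of \cite{LRRV1}. It needs no finite generation, and it includes negative
$K$-theory. In particular, under the hypotheses of their Main Theorem the whole Farrell-Jones
assembly map is rationally injective, not just its connective part. The following consequences
require no hypothesis at all.

\begin{corollary}\label{cor:all}
For every group $G$ the following maps are injective. The colimits are taken over the finite
subgroups $H$ of $G$ and the maps between them induced by conjugation in $G$.
\begin{enumerate}
\item $\colim_H\Wh(H)\otimes\IQ\to\Wh(G)\otimes\IQ$.
\item $\colim_HK_{-1}(\IZ H)\otimes\IQ\to K_{-1}(\IZ G)\otimes\IQ$.
\item $\alpha_1\colon A_1(k)\to K_1(kG)\otimes\IQ$, for every field $k$ of characteristic zero.
\item $\bigoplus_{s+t=n}H_s(BG;\IQ)\otimes K_t(\IZ)\to K_n(\IZ G)\otimes\IQ$, for $n\leq7$.
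\end{enumerate}
\end{corollary}

Statement (i) is \cite[Theorem~1.1]{LRRV1} without its assumption that $H_1$ and $H_2$ of all
centralizers are finitely generated. For the contribution of a single normal finite subgroup it
goes back to L\"uck and R{\o}rdam \cite{LRo}.

The $p$-completed topological cyclic homology of a $\IQ$-algebra is zero, so the cyclotomic
trace does not apply directly to $\IQ G$. Localization at the Morava $K$-theory $K(1)$ for the
prime $p$ removes this obstacle. We write $\JH^G(\uE G;\JE)$ for the spectrum whose homotopy
groups are $H_\ast^G(\uE G;\JE)$.

\begin{theorem}[Splitting Result for $p$-adic and complex coefficients]\label{the:split}
\mbox{}\\
Let $G$ be any group and $p$ a prime. Let $L$ be an algebraic extension of $\IQ_p$, or let
$L=\IC$. Then the localized assembly map
\[
\LK\JH^G(\uE G;\JK L)\to\LK\JK(LG)
\]
has a left inverse.
\end{theorem}

A $K(n)$-local injectivity result of a different kind, for the classical assembly map of a
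finite group, is due to Malkiewich \cite{Mal}.

\begin{theorem}[Detection Result for number fields]\label{the:F}
\mbox{}\\
Let $R$ be a number field $F$, or a Dedekind domain with quotient field $F$.
\begin{enumerate}
\item If $\uE G$ has a cocompact model, then $\alpha_n$ is injective on the direct sum of all
$A_{C,s,t}(R)$ with $s+t=n$ such that $t\leq1$ or $\Reg(F(\zeta_{|C|}),t,1)$ holds.
\item If $BG$ has a finite dimensional model, then $\alpha_n$ is injective on the direct sum of
$A_{1,n,0}(R)$ and all $\overline{A}_{1,n-t,t}(R)$ such that $t=1$, or $t\geq2$ and
$\Reg(F,t,1)$ holds.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Q}
Let $R$ be a subring of $\IQ$, and suppose that $\uE G$ has a cocompact model. Suppose that the
order of each finite cyclic subgroup has the form $p^k$ or $2p^k$ with $p$ a regular prime,
where $2$ counts as regular. Then $\alpha_n$ is injective for all $n$. In particular, if $BG$
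has a finite model, then
\[
\bigoplus_{s+t=n}H_s(BG;\IQ)\otimes K_t(\IQ)\to K_n(\IQ G)\otimes\IQ
\]
is injective for all $n$.
\end{corollary}

The treatment of $K_{-1}$ rests on a vanishing result. For a commutative ring $\Lambda$, the
Dennis trace maps $K_n(\Lambda G)$ to
$\bigoplus_{(g)}H_n(BZ_G\langle g\rangle;\Lambda)$, the sum being over the conjugacy classes of
elements. Evaluating $\phi\in H^n(BZ_G\langle g\rangle;\IZ)$ on the summand for $(g)$ gives
$\tau_{g,\phi}\colon K_n(\Lambda G)\to\Lambda$.

\begin{theorem}[Vanishing Result]\label{the:vanish}
\mbox{}\\
Let $\calo$ be the ring of integers in a finite extension of $\IQ_p$. Suppose that
$\calo=\IZ_p$ or that $\uE G$ has a cocompact model. If $g\in G$ has finite order divisible by
$p$, then $\tau_{g,\phi}$ is zero on $K_n(\calo G)$ for all $n$ and $\phi$.
\end{theorem}

Hence $\tau_{g,\phi}$ vanishes on $K_n(\IZ G)$ for every group $G$ and every $g\neq1$ of finite
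order. For $n=0$ this is due to Linnell \cite{Lin}. The vanishing result
\cite[Theorem~0.15]{LR} says more, but assumes the Farrell-Jones Conjecture.

\begin{remark}
The statement one would like to have is that $\alpha_n$ is injective for all groups, with $R$ a
number field or its ring of integers. We do not prove this. First, we say nothing about the
subspaces $N_s$ when $t\neq0$. They contain the divisible homology classes, which
$p$-completion destroys, compare \cite[Remark~3.7]{LRRV1}. Second, $\Reg$ remains a hypothesis
for $t\geq 2$ outside the known cases. Third, Theorem~\ref{the:F} needs a bound on the
dimension, because $K(1)$-localization can kill homology classes of infinite dimensional
spaces.
\end{remark}

The remaining sections are these.

\smallskip
\begin{tabular}{ll}
\ref{sec:outline}. & Outline of the method\\
\ref{sec:proofs}. & Proofs\\
\ref{sec:cyclic}. & Computations for finite cyclic groups\\
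\ref{sec:eval}. & Evaluating the traces on integral classes\\
\ref{sec:split}. & Splitting the localized assembly map\\
\ref{sec:neg}. & Negative $K$-theory
\end{tabular}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Outline of the method}\label{sec:outline}

\subsection{The Chern character}
Let $\JE$ be a functor from groupoids to spectra that preserves equivalences. We view it as a
functor on the $\infty$-category of homotopy $1$-types and write $\JE(\Gamma)$ for its value
on $B\Gamma$. The multiplication $Z_GC\times C\to G$ gives a map $BZ_GC\to\map(BC,BG)$, and
hence a map
\[
\mu_C\colon (BZ_GC)_+\wedge\JE(C)\to\JE(G),
\]
which is natural in $\JE$. The next result is \cite{L} in the form given in
\cite[Theorem~1.13, Remark~1.14, Proposition~6.5 and Section~7]{LR}. The description by means
of $\mu_C$ is the definition of the Chern character in \cite{L}.

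\begin{theorem}[L\"uck]\label{the:chern}
Let $\JE(\Gamma)$ be $\JK(R\Gamma)$, $\LK\JK(R\Gamma)$ or $\JTC(R\Gamma)\pc$. There is an
isomorphism
\[
\bigoplus_C\bigoplus_{s+t=n}
\Big(H_s(BZ_GC;\IQ)\otimes\theta_C\big(\pi_t\JE(C)\otimes\IQ\big)\Big)^{W_GC}
\xrightarrow{\cong}H_n^G(\uE G;\JE)\otimes\IQ .
\]
It is natural for ring homomorphisms and for $\JK\to\LK\JK$. Its composite with the assembly
map is induced by the maps $\mu_C$.
\end{theorem}

For $z\in A_n(R)$ with components $z_{C,s,t}$ and for $\phi\in H^s(BZ_GC;\IZ)$, define the
\emph{contraction}
\[
z^\phi_{C,s,t}=(\phi\otimes\id)(z_{C,s,t})\in\theta_C\big(K_t(RC)\otimes\IQ\big).
\]
Integral classes separate the points of $V_s$. Therefore an element of
$\overline{A}_{C,s,t}(R)$ is zero if all of its contractions are zero.

\subsection{Results from the literature}
Let $\mathcal{L}B\Gamma$ be the free loop space, let $\psi$ be its self-map which traverses a
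loop $p$ times, and put $Y(\Gamma)=(\mathcal{L}B\Gamma)_{hS^1}$. Let $\IS$ be the sphere
spectrum and $\JT(\Gamma)=\JTC(\IS[\Gamma])\pc$. We use the following results.

\smallskip\noindent
{\bf (A)} \cite[Section~5]{BHM}, \cite[Theorem~IV.3.6]{NS}. There is a cartesian square,
natural in the space $B\Gamma$,
\[
\xymatrix@R=1.6em{
\JT(\Gamma)\ar[r]\ar[d] & \Sigma\big(\Sigma^\infty_+Y(\Gamma)\big)\pc\ar[d]^{\tr}\\
(\Sigma^\infty_+\mathcal{L}B\Gamma)\pc\ar[r]^{1-\psi} & (\Sigma^\infty_+\mathcal{L}B\Gamma)\pc .}
\]
The left arrow is the canonical map to $\JTHH$, and $\tr$ is the $S^1$-transfer.

\smallskip\noindent
{\bf (B)} \cite{HM}. If $B$ is a $\IZ_p$-algebra which is finitely generated as a module, then
the cyclotomic trace from connective $K$-theory induces isomorphisms
$K_t(B;\IZ_p)\cong\pi_t\JTC(B)\pc$ for $t\geq0$.

\smallskip\noindent
{\bf (C)} \cite[Theorem~2.7]{CMM}. On connective cyclotomic spectra, $\JTC/p$ commutes with
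filtered colimits. Being exact, it then commutes with all colimits.

\smallskip\noindent
{\bf (D)} \cite[Theorem~1.1]{BCM}. For every associative ring $B$, the map
$\JK(B)\to\JK(B[1/p])$ is a $K(1)$-equivalence.

\smallskip\noindent
{\bf (E)} For a finite extension $L$ of $\IQ_p$ and $t\geq2$, the map
$K_t(L;\IZ_p)\to\pi_t\LK\JK(L)$ is bijective. This is the Lichtenbaum-Quillen property, see for
instance \cite{CM}.

\smallskip\noindent
{\bf (F)} \cite{Cas}. Every finitely generated domain of characteristic zero is isomorphic to a
subring of $\IZ_p$ for some prime $p$.

\subsection{General strategy}\label{subsec:strategy}
Let $\IS_p$ be the $p$-completed sphere spectrum. The map $\IS_p[\Gamma]\to\IZ_p\Gamma$ is an
isomorphism on $\pi_0$ and a rational equivalence, so it is a rational equivalence on
$K$-theory \cite{Wal}. Moreover $\JTC(\IS_p[\Gamma])\pc\simeq\JT(\Gamma)$. Put
$\JD(\Gamma)=\Sigma(H\IZ\wedge Y(\Gamma)_+)\pc$. The cyclotomic trace, the upper arrow in (A)
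and the Hurewicz map give natural transformations
\[
\JK(\IZ_p\Gamma)\xleftarrow{\simeq_\IQ}\JK(\IS_p[\Gamma])\to\JT(\Gamma)\to\JD(\Gamma).
\]
We obtain homomorphisms
\[
\trc\colon K_t(\IZ_p\Gamma)\otimes\IQ\to\pi_t\JT(\Gamma)\otimes\IQ,
\qquad
\gamma\colon K_t(\IZ_p\Gamma)\otimes\IQ\to\pi_t\JD(\Gamma)\otimes\IQ
\]
that commute with the maps $\mu_C$. The map $\gamma$ is a homological version of the trace to
the functor $C$ of \cite{BHM} and \cite{LRRV1}. In degree one it plays the role of the integral
logarithm of Oliver and Taylor \cite{Oli}.

The finiteness hypotheses in \cite{BHM} and \cite{LRRV1} serve to commute a homotopy limit with
the assembly map. We never compute $\JD(G)$, and so avoid this step. We only use that an
integral cohomology class of $Y(G)$ extends over the $p$-completion. The map $\gamma$ does not
respect the decomposition according to $C$, but it is triangular with respect to the order of
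$C$. This leads to the first of our two technical results.

\begin{theorem}\label{the:padic}
Let $G$ be any group, and let $z\in A_n(\IZ_p)$ satisfy $\alpha_n(z)=0$. Then for $t\geq1$
every contraction $z^\phi_{C,s,t}$ maps to zero in $K_t(\IZ_pC;\IZ_p)\otimes\IQ$.
\end{theorem}

The second one comes from the arithmetic square and Theorem~\ref{the:vanish}.

\begin{theorem}\label{the:neg}
Let $R$ be a Dedekind domain whose quotient field $F$ is a number field. Suppose that $F=\IQ$
or that $\uE G$ has a cocompact model. If $z\in\bigoplus_CA_{C,n+1,-1}(R)$ satisfies
$\alpha_n(z)=0$, then all contractions of $z$ are zero.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs}\label{sec:proofs}

Here we deduce the detection results from Theorems~\ref{the:split}, \ref{the:padic}
and~\ref{the:neg} and from Section~\ref{sec:cyclic}. Theorem~\ref{the:padic} is proved in
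Section~\ref{sec:eval}, Theorem~\ref{the:split} in Section~\ref{sec:split}, and
Theorem~\ref{the:neg} in Section~\ref{sec:neg}. The two cases of Theorem~\ref{the:vanish} are
treated at the ends of Sections~\ref{sec:eval} and~\ref{sec:split}.

\subsection{Proof of Theorem~\ref{the:main}}
It is enough to show the following.

\begin{proposition}\label{prop:01}
Let $R$ be as in Theorem~\ref{the:main} and let $z\in\ker\alpha_n$. Then $z_{C,n,0}=0$ and
$z^\phi_{C,n-1,1}=0$ for all $C$ and $\phi$.
\end{proposition}

\begin{proof}
We may replace $R$ by any $R$-algebra $R'$ for which
$K_t(RC)\otimes\IQ\to K_t(R'C)\otimes\IQ$ is injective for $t=0,1$ and all $C$. In cases (ii)
and (iii) we take the quotient field, see Lemma~\ref{lem:rings}. In case (i) we may assume that
$R$ is simple, and we extend scalars from its center to a finite splitting field. This is
rationally injective on $K$-groups by the transfer. By Morita invariance we may therefore
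assume that $R=k$ is a field of characteristic zero.

By \cite[Theorems~1.7 and~1.13]{LR}, the composite of $\alpha_n$ with the Dennis trace is a map
which respects the summands, followed by an injection. The first map is injective on the
summands with $t=0$ by \cite[Proposition~3.3]{LR}. Thus $z_{C,n,0}=0$.

Since $K$-theory commutes with filtered colimits, $z$ is the image of some
$y\in A_n(B)$ with $\alpha_n(y)=0$, for a finitely generated subring $B\subseteq k$. Choose an
embedding $B\subseteq\IZ_p$ by (F). By Theorem~\ref{the:padic}, the element
$\eta=y^\phi_{C,n-1,1}$ dies in $K_1(\IZ_pC;\IZ_p)\otimes\IQ$. The group
$K_1(\IZ_pC)=(\IZ_pC)^\times$ is the product of a finite group and a finitely generated
$\IZ_p$-module, so its map to $K_1(\IZ_pC;\IZ_p)$ has finite kernel. Hence
$\det\eta\in(BC)^\times\otimes\IQ$ dies in $(\IZ_pC)^\times\otimes\IQ$. As $BC\to\IZ_pC$ is
injective, $\det\eta=0$. Finally $K_1(kC)=(kC)^\times$, so the image $z^\phi_{C,n-1,1}$ of
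$\eta$ is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{the:Z}}
Condition $\Reg$ passes to subfields, since field extensions of finite degree are rationally
injective on $K$-groups. For a number field $F$, the algebra $FC$ is a product of subfields of
$F(\zeta_{|C|})$. So $\Reg(F(\zeta_{|C|}),t,N)$ implies that
\begin{equation}\label{eq:regC}
K_t(FC)\otimes\IQ\to\prod_{p\nmid N}\prod_{v|p}\big(K_t(F_vC;\IZ_p)\otimes\IQ\big)
\quad\text{is injective.}
\end{equation}

Let $z$ lie in the direct sum in question, with $\alpha_n(z)=0$. Its components with $t=0,1$
vanish by Proposition~\ref{prop:01}. For $t\geq2$, apply Theorem~\ref{the:padic} to the images
of $z$ under $R\to\IZ_p$ for all $p\nmid N$. By \eqref{eq:regC} and Lemma~\ref{lem:rings}, all
contractions $z^\phi_{C,s,t}$ vanish, and hence so does $z_{C,s,t}$. Only components with
$t=-1$ remain, and they vanish by Theorem~\ref{the:neg}. \qed

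\subsection{Proof of Corollary~\ref{cor:all}}
By \cite{L}, $\colim_HK_t(\IZ H)\otimes\IQ=\bigoplus_CA_{C,0,t}(\IZ)$, and these summands agree
with $\overline{A}_{C,0,t}(\IZ)$. For finite $H$ we have
$\Wh(H)\otimes\IQ=K_1(\IZ H)\otimes\IQ$, whereas $\Wh(G)\otimes\IQ$ is the quotient of
$K_1(\IZ G)\otimes\IQ$ by the image of $A_{1,1,0}(\IZ)=H_1(BG;\IQ)$. So (i) follows from
Theorem~\ref{the:main} with $n=1$. So does (iii), because $kC$ has no negative $K$-groups.
Statement (ii) is Theorem~\ref{the:Z} with $n=-1$.

Both sides of (iv) commute with filtered colimits of groups, so we may assume that $G$ is
finitely presented. By Borel's computation only $t=0$ and $t=5$ contribute. For $t=5$ we have
$s\leq2$, and then $H_s(BG;\IZ)$ is finitely generated. Now use Theorem~\ref{the:Z} and
Lemma~\ref{lem:regular}. \qed

\subsection{Proof of Theorem~\ref{the:F}}
Let $z$ lie in the direct sum in question, with $\alpha_n(z)=0$. Let $L=F_v$ for a place $v$
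over a prime $p$. By Theorem~\ref{the:split}, $z$ maps to zero in
$\pi_n\LK\JH^G(\uE G;\JK L)\otimes\IQ$. We claim that every contraction $z^\phi_{C,s,t}$ maps to
zero in $\pi_t\LK\JK(LC)\otimes\IQ$.

In case (i), $\JH^G(\uE G;-)$ is a finite colimit, and therefore
\[
\LK\JH^G(\uE G;\JK L)\simeq\JH^G(\uE G;\LK\JK L).
\]
The claim follows from the naturality in Theorem~\ref{the:chern}. In case (ii), $G$ is
torsion-free and $\JH^G(\uE G;\JK L)=BG_+\wedge\JK(L)$. Since $BG$ is finite dimensional and the
positive stable stems are finite, a non-zero multiple of $\phi$ is induced by a stable map
$f\colon\Sigma^\infty_+BG\to\Sigma^s\IS$. The map $\LK(f\wedge\id)$ sends the image of $z$ to
that multiple of the image of $z^\phi_{1,s,n-s}$, which proves the claim.

For $t\geq2$, the claim for all $v$, together with (E), \eqref{eq:regC} and
Lemma~\ref{lem:rings}, gives $z^\phi_{C,s,t}=0$. The cases $t=0,1$ are covered by
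Proposition~\ref{prop:01}. In case (ii) there are no other components. In case (i) the groups
$H_s(BZ_GC;\IZ)$ are finitely generated \cite[Section~2]{LRRV1}, so $N_s=0$. Thus only
components with $t=-1$ remain, and Theorem~\ref{the:neg} applies. (If $R=F$, they are zero
anyway.) \qed

\subsection{Proof of Corollary~\ref{cor:Q}}
Combine Theorem~\ref{the:F}\,(i) with Lemma~\ref{lem:regular}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Computations for finite cyclic groups}\label{sec:cyclic}

In this section $C$ is a finite cyclic group. The first and the last lemma are well known.

\begin{lemma}\label{lem:rings}
Let $R$ be as in case {\rm(ii)} or {\rm(iii)} of Theorem~\ref{the:main}, with quotient field
$k$. Then $K_t(RC)\otimes\IQ\to K_t(kC)\otimes\IQ$ is injective for $t=0,1$. In case
{\rm(iii)} it is injective for all $t\geq0$, and $K_t(RC)=0$ for $t\leq-2$.
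\end{lemma}

\begin{proof}
In case (ii), $RC$ is a finite product of local rings. So $K_0(RC)$ is free on the primitive
idempotents and $K_1(RC)=(RC)^\times$. Both groups inject into the corresponding groups of
$kC$.

In case (iii), $RC$ is noetherian of dimension at most one and has torsion Picard group. This
settles $t=0$ and $t\leq-2$. Let $M\subseteq kC$ be the maximal $R$-order. The conductor square
of $RC\subseteq M$ has a rational Mayer-Vietoris sequence \cite{Cha}, and finite rings have
finite $K$-groups in positive degrees. Hence $K_t(RC)\otimes\IQ\cong K_t(M)\otimes\IQ$ for
$t\geq1$. This group injects into $K_t(kC)\otimes\IQ$ by the localization sequence.
\end{proof}

Let $u\in H^2(Y(\Gamma);\IZ)$ be pulled back from the generator of $H^2(BS^1;\IZ)$. The space
$Y(C)$ is of finite type. It has one component $Y_h(C)$ for each $h\in C$, and
$H^\ast(Y_h(C);\IQ)=\IQ[u]$. Hence
\[
\pi_t\JD(C)\otimes\IQ=H_{t-1}(Y(C);\IQ_p)
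\]
is zero unless $t=2j+1$ with $j\geq0$. In that case, evaluating $u^j$ on each component
identifies it with the space of functions $C\to\IQ_p$. We write $h\mapsto\gamma_h(\xi)$ for the
function corresponding to $\gamma(\xi)$.

\begin{lemma}\label{lem:gamma}
Let $t\geq1$ and $\xi\in\theta_C(K_t(\IZ_pC)\otimes\IQ)$. Suppose that $t$ is even, or that
$\gamma_g(\xi)=0$ for every generator $g$ of $C$. Then $\gamma(\xi)=0$, and $\xi$ maps to zero
in $K_t(\IZ_pC;\IZ_p)\otimes\IQ$.
\end{lemma}

\begin{proof}
The groups $\pi_t(\Sigma^\infty_+\mathcal{L}BC)\pc$ are finite for $t\geq1$. By (A), the map
$\pi_t\JT(C)\otimes\IQ\to\pi_t\JD(C)\otimes\IQ$ is therefore bijective for $t\geq1$. The same
holds for each subgroup of $C$. On functions, induction from a subgroup is extension by zero.
So the hypothesis says that $\gamma(\xi)$ is a sum of elements induced from proper subgroups,
and then so is $\trc(\xi)$.

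The Burnside ring acts through induction and restriction, which are given by exact functors on
perfect modules. Hence $\theta_C$ commutes with $\trc$. It annihilates elements induced from
proper subgroups, see the proof of \cite[Lemma~7.4]{LR}. Thus
$\trc(\xi)=\theta_C\trc(\xi)=0$. It follows that $\gamma(\xi)=0$ and that $\xi$ dies in
$\pi_t\JTC(\IZ_pC)\pc\otimes\IQ$. Now apply (B).
\end{proof}

\begin{lemma}\label{lem:regular}
Let $p$ be $2$ or an odd regular prime, and let $E$ be a subfield of $\IQ(\zeta_{p^l})$ for
some $l$. Then $\Reg(E,t,1)$ holds for all $t\geq2$.
\end{lemma}

\begin{proof}
For even $t$ the group $K_t(E)\otimes\IQ$ is zero. For $t=2i-1$ the \'etale Chern class embeds
it into $H^1(\calo_E[1/p];\IZ_p(i))\otimes\IQ$, compatibly with the Chern class on
$K_t(E_p;\IZ_p)$, see \cite{Sou}. Here $E_p$ is the completion at the only prime over $p$. So
it suffices to show that
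$H^1(\calo_E[1/p];\IZ/p^m(i))\to H^1(E_p;\IZ/p^m(i))$ is injective for all $m$.

Let $\kappa$ be in the kernel. Put $E'=\IQ(\zeta_{p^l})$, with $l$ enlarged so that
$l\geq\max(m,2)$. Over $E'$ the class $\kappa$ becomes a character of $p$-power order which is
unramified everywhere. It is trivial, because $p$ does not divide the class number of $E'$
\cite[Section~10.1]{Was}. So $\kappa$ is inflated from $\Gal(E'/E)=\Gal(E'_p/E_p)$. Inflation is
injective on $H^1$, also locally, and hence $\kappa=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Evaluating the traces on integral classes}\label{sec:eval}

\subsection{Cohomology classes on the free loop space}
Let $g\in G$ have finite order and put $Z=Z_G\langle g\rangle$. The component
$\mathcal{L}_gBG$ of the free loop space is a model for $BZ$, and an orbit of the circle action
represents $g$. So the corresponding component $Y_g(G)$ of $Y(G)$ has fundamental group
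$Z/\langle g\rangle$. We obtain a map
\[
q\colon Y_g(G)\to B(Z/\langle g\rangle)
\]
whose restriction to $\mathcal{L}_gBG$ is induced by the projection.

\begin{lemma}\label{lem:extend}
If $g^M=1$ and $\phi\in H^s(BZ;\IZ)$, then $M^s\phi$ is inflated from a class
$\overline\phi\in H^s(B(Z/\langle g\rangle);\IZ)$. In particular it extends to $Y_g(G)$.
\end{lemma}

\begin{proof}
By the Lyndon-Hochschild-Serre spectral sequence, the cokernel of inflation has a filtration by
subquotients of $H^{s-j}(Z/\langle g\rangle;H^j(\langle g\rangle;\IZ))$ for $1\leq j\leq s$.
Each of these groups is annihilated by $M$.
\end{proof}

Let $C$ be a finite cyclic subgroup and $h\in C$. We write $h\sim g$ if $h=aga^{-1}$ for some
$a\in G$. In this case let $\phi_h\in H^s(BZ_GC;\IZ)$ be the pullback of $\phi$ along
$Z_GC\to Z$, $y\mapsto a^{-1}ya$. It does not depend on $a$.

For the free loop space, $\mu_C$ is induced by a map
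$BZ_GC\times\mathcal{L}BC\to\mathcal{L}BG$, which is $S^1$-equivariant for the trivial action on
the first factor. On the component of $h$ it is given by the multiplication
$Z_GC\times C\to Z_G\langle h\rangle$. It lands in $\mathcal{L}_gBG$ if and only if $h\sim g$.
Since $C$ is finite, we then have the following equalities of rational cohomology classes:
\begin{equation}\label{eq:pullback}
\begin{aligned}
\mu_C^\ast\phi&=\phi_h\times1 &&\text{on } BZ_GC\times\mathcal{L}_hBC,\\
\mu_C^\ast(q^\ast\overline\phi\cup u^j)&=M^s\phi_h\times u^j &&\text{on } BZ_GC\times Y_h(C).
\end{aligned}
\end{equation}
For the second line, note that the composite with $q$ is determined by its effect on
fundamental groups, so it factors through $B(Z_GC\times C/\langle h\rangle)$.

Suppose now that $C=\langle g\rangle$. The elements $h\in C$ with $h\sim g$ form a free
$W_GC$-orbit. Let $\ell_h$, for $h\in C$, be linear maps on $\theta_C(K_t(RC)\otimes\IQ)$ with
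$\ell_{wh}(w\xi)=\ell_h(\xi)$ for $w\in W_GC$. Since $z\in A_{C,s,t}(R)$ is invariant, we have
$z^{\phi_{wg}}=w(z^\phi)$, and therefore
\begin{equation}\label{eq:weyl}
\sum_{h\in C,\;h\sim g}\ell_h\big(z^{\phi_h}\big)=|W_GC|\cdot\ell_g\big(z^\phi\big).
\end{equation}

\subsection{Proof of Theorem~\ref{the:padic}}
By Lemma~\ref{lem:gamma} it suffices to fix $t=2j+1$ and $s=n-t$, and to show that
$\gamma(z^\phi_{C,s,t})=0$ for all $C$ and $\phi$. Suppose that this fails. Only finitely many
components of $z$ are non-zero, so we can choose a counterexample $(C_0,\phi)$ with $|C_0|$
maximal.

Let $g$ be any generator of $C_0$, let $M=|C_0|$, and choose $\overline\phi$ as in
Lemma~\ref{lem:extend}. Let $\Phi\in H^{n-1}(Y(G);\IZ)$ be equal to
$q^\ast\overline\phi\cup u^j$ on $Y_g(G)$ and to zero on all other components. It is
represented by a map $H\IZ\wedge Y(G)_+\to\Sigma^{n-1}H\IZ$. Suspending and completing gives
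\[
\lambda\colon\JD(G)\to\Sigma^nH\IZ_p .
\]
For each $C$ we have $\JD(C)=\Sigma H\IZ_p\wedge Y(C)_+$. The composite $\lambda\circ\mu_C$ is
the evaluation of $\mu_C^\ast\Phi$ on homology with $\IZ_p$-coefficients. Indeed, the two maps
have $p$-complete target, and they agree after precomposition with the $p$-adic equivalence
\[
(BZ_GC)_+\wedge\Sigma H\IZ\wedge Y(C)_+\to(BZ_GC)_+\wedge\JD(C).
\]
By \eqref{eq:pullback}, only components of $z$ in bidegree $(s,t)$ contribute to
$\lambda\gamma\alpha_n(z)$, and we get
\[
0=\lambda\gamma\alpha_n(z)=M^s\sum_C\;\sum_{h\in C,\;h\sim g}
\gamma_h\big(z^{\phi_h}_{C,s,t}\big).
\]
The classes $\phi_h$ are integral. So the terms with $|C|>|C_0|$ vanish by maximality. If
$|C|\leq|C_0|$ and $C$ contains a conjugate of $g$, then $C=C_0$. Now \eqref{eq:weyl} gives
$\gamma_g(z^\phi_{C_0,s,t})=0$. This holds for every generator $g$, so
$\gamma(z^\phi_{C_0,s,t})=0$ by Lemma~\ref{lem:gamma}. This is a contradiction. \qed

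\subsection{Proof of Theorem~\ref{the:vanish} for $\calo=\IZ_p$}
Let $b\in K_n(\IZ_pG)$, with Dennis trace $d\in H_n(\mathcal{L}BG;\IZ_p)$. As $\IZ_p$ is
torsion-free, we may replace $b$ by a non-zero multiple and assume that it lifts to
$K_n(\IS_p[G])$. By (A) we obtain elements
\[
\widehat d\in\pi_n(\Sigma^\infty_+\mathcal{L}BG)\pc,\qquad
e\in\pi_{n-1}(\Sigma^\infty_+Y(G))\pc
\qquad\text{with}\quad(1-\psi)\widehat d=\tr(e).
\]
The elements $\widehat d$ and $d$ have the same image in
$\pi_n(H\IZ\wedge\mathcal{L}BG_+)\pc$.

Extend $\phi$ by zero to $\mathcal{L}BG$, and put $\phi_k=(\psi^k)^\ast\phi$ for $k\geq0$. This
class is supported on the components of those $h$ for which $h^{p^k}\sim g$. Since $p$ divides
the order $|g|$ of $g$, every such $h$ has order exactly $p^k|g|$. By Lemma~\ref{lem:extend}, a
non-zero multiple of $\phi_k$ extends to $Y(G)$. On cohomology, $\tr$ induces integration along
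the fiber of $\mathcal{L}BG\to Y(G)$, which kills classes pulled back from $Y(G)$. Hence
$\tr^\ast\phi_k$ is a torsion class, and the map
$(\Sigma^\infty_+\mathcal{L}BG)\pc\to\Sigma^nH\IZ_p$ defined by $\phi_k$ sends $\tr(e)$ to zero.
This shows
\[
\langle\phi_k,d\rangle=\langle\phi_{k+1},d\rangle\quad\text{for all }k\geq0.
\]
The class $d$ is supported on finitely many components, while the supports of the $\phi_k$ are
pairwise disjoint. So $\langle\phi_k,d\rangle=0$ for large $k$, and hence
$\tau_{g,\phi}(b)=\langle\phi_0,d\rangle=0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Splitting the localized assembly map}\label{sec:split}

The splitting in the next lemma comes from \cite{LRRV2}, where the assembly map for $\JTC$ is
shown to be split injective if $\uE G$ has finite type. After $p$-completion, (C) makes that
hypothesis unnecessary.

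\begin{lemma}\label{lem:TC}
For every ring $B$ and every group $G$ there is a decomposition of cyclotomic spectra
$\JTHH(BG)\simeq X^{\mathrm{fin}}\vee X^{\infty}$, corresponding to the elements of finite and
of infinite order. The composite
\[
\JH^G(\uE G;\JTC\,B)\to\JTC(BG)\to\JTC(X^{\mathrm{fin}})
\]
is a $p$-adic equivalence. Here $BG$ denotes the group ring.
\end{lemma}

\begin{proof}
The cyclotomic spectrum in question is the smash product of $\JTHH(B)$ with the suspension
spectrum of the free loop space of the classifying space of $G$. On the second factor the
Frobenius is induced by $\psi$, see \cite[Section~IV.3]{NS}. An element $g$ has finite order if
and only if $g^p$ has. So the circle action and $\psi$ respect the partition of the loop space
into components of finite and of infinite order. This gives the decomposition.

Colimits of cyclotomic spectra are formed on underlying spectra. Hence
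$\JH^G(\uE G;\JTHH\,B)\to X^{\mathrm{fin}}$ is a map of connective cyclotomic spectra. It is an
equivalence by \cite[Theorem~6.1]{LRRV1}. By (C), $\JTC/p$ commutes with the colimit defining
its source.
\end{proof}

\subsection{Proof of Theorem~\ref{the:split}}
The field $\IC$ is isomorphic to an algebraic closure of $\IQ_p$, so we may assume that $L$ is
algebraic over $\IQ_p$. Let $\calo$ be its valuation ring, so that $L=\calo[1/p]$. Consider the
commutative diagram of assembly maps
\[
\xymatrix@R=1.6em{
\JH^G(\uE G;\JK L)\ar[d] & \JH^G(\uE G;\JK\calo)\ar[l]\ar[r]\ar[d] &
\JH^G(\uE G;\JTC\,\calo)\ar[d]\\
\JK(LG) & \JK(\calo G)\ar[l]\ar[r] & \JTC(\calo G).}
\]
The class of $K(1)$-equivalences is closed under colimits. So by (D), both arrows pointing left
are $K(1)$-equivalences.

Let $H$ be a finite group. If $L$ is finite over $\IQ_p$, then by (B) the fiber of
$\JK(\calo H)\to\JTC(\calo H)$ is bounded above modulo $p$, and hence $K(1)$-acyclic. By (C) it
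is then $K(1)$-acyclic for all $L$, as $\calo$ is a filtered union of such rings. Thus the upper
arrow pointing right is a $K(1)$-equivalence as well.

By Lemma~\ref{lem:TC}, the right vertical arrow has a left inverse after $K(1)$-localization.
Therefore so has the middle one, and hence the left one. \qed

\subsection{Proof of Theorem~\ref{the:vanish} for cocompact $\uE G$}
The homomorphism $\tau_{g,\phi}$ factors through the cyclotomic trace and the map
\[
\JTC(\calo G)\pc\to(H\calo\wedge\mathcal{L}BG_+)\pc\xrightarrow{\phi}\Sigma^nH\calo .
\]
This map is zero on the summand $\JTC(X^\infty)\pc$. By Lemma~\ref{lem:TC} and cocompactness,
the other summand is $\JH^G(\uE G;(\JTC\,\calo)\pc)$. By Theorem~\ref{the:chern}, its rational
homotopy is spanned by elements $\mu_C(x\otimes\eta)$ with
$\eta\in\pi_t\JTC(\calo C)\pc\otimes\IQ$.

Consider the image of $\eta$ in $H_t(\mathcal{L}BC;\calo)\otimes\IQ$. It is zero for $t\neq0$.
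For $t=0$, (B) shows that it is a $\IQ_p$-linear combination of idempotents of $\calo C$. These
are supported on elements of order prime to $p$, none of which is conjugate to $g$. So
$\mu_C(x\otimes\eta)$ is sent to zero. Since $\calo$ is torsion-free, the theorem follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Negative $K$-theory}\label{sec:neg}

This section contains the proof of Theorem~\ref{the:neg}. Put $s=n+1$, and let $m$ be the
product of the orders of those $C$ for which $z_{C,s,-1}\neq0$. Put
\[
\widehat R=\prod_{\fp|m}R_\fp,\qquad\widehat F=\widehat R[1/m]=\prod_{\fp|m}F_\fp ,
\]
where $\fp$ runs over the primes of $R$ containing $m$ and $R_\fp$ is the completion. The
arithmetic square yields a fiber sequence, natural in $B\Gamma$,
\[
\JK(R[1/m]\Gamma)\vee\JK(\widehat R\Gamma)\to\JK(\widehat F\Gamma)
\xrightarrow{\partial}\Sigma\JK(R\Gamma),
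\]
see \cite[Section~V.7]{Wei}. If $|C|$ divides $m$, then $K_{-1}(R[1/m]C)$ and
$K_{-1}(\widehat RC)$ vanish, so $\partial\colon K_0(\widehat FC)\to K_{-1}(RC)$ is surjective,
compare \cite{Car}. This map commutes with $\theta_C$ and with the action of $W_GC$. Hence there
is $w\in\bigoplus_CA_{C,s,0}(\widehat F)$ with $\partial w=z$, involving only those $C$ that
occur in $z$. We have $\partial\alpha_s(w)=\pm\alpha_n(z)=0$. So $\alpha_s(w)$ is the sum of the
images of elements
\[
a\in K_s(R[1/m]G)\otimes\IQ\qquad\text{and}\qquad b\in K_s(\widehat RG)\otimes\IQ .
\]

Fix $C$ with $z_{C,s,-1}\neq 0$ and a class $\phi\in H^s(BZ_GC;\IZ)$. Write
$w^\phi_{C,s,0}=(\xi_\fp)_\fp$ with $\xi_\fp\in\theta_C(K_0(F_\fp C)\otimes\IQ)$. We have to show
that $\partial(\xi_\fp)_\fp=0$. If $\fp$ does not divide $|C|$, then $R_\fp C$ is a product of
discrete valuation rings, so $\xi_\fp$ comes from $K_0(R_\fp C)\otimes\IQ$. Moreover
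$K_0(R[1/m]C)\to K_0(FC)$ is surjective. It therefore suffices to find one element of
$K_0(FC)\otimes\IQ$ which maps to $\xi_\fp$ for all $\fp$ dividing $|C|$. We may assume that
such primes exist.

Let $r(\xi)=\sum_{h\in C}r_h(\xi)h$ denote the Hattori-Stallings trace. For a field $k$ of
characteristic zero, $r$ maps $K_0(kC)\otimes\IQ$ isomorphically onto the $\IQ$-span of the
primitive idempotents of $kC$. A finite $C$-set $S$ acts on $kC$ by multiplying $h$ with
$|S^h|$. So $r(\xi)$ is supported on the generators of $C$ if $\xi=\theta_C\xi$. This applies to
every finite cyclic subgroup of $G$.

Let $g$ generate $C$ and let $\fp$ divide $|C|$. By what was just said, only the summand for $C$
contributes to $\tau_{g,\phi}(\alpha_s(w)_\fp)$. Using \eqref{eq:pullback} and \eqref{eq:weyl}
we obtain
\[
|W_GC|\cdot r_g(\xi_\fp)=\tau_{g,\phi}\big(\alpha_s(w)_\fp\big)
=\tau_{g,\phi}(a)+\tau_{g,\phi}(b_\fp).
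\]
The last term is zero by Theorem~\ref{the:vanish}; note that $R_\fp=\IZ_p$ if $F=\IQ$. The
element $\tau_{g,\phi}(a)$ lies in $F$ and does not depend on $\fp$. Thus there is a single
element $e\in FC$ with $r(\xi_\fp)=e$ for all $\fp$ dividing $|C|$.

Fix one such $\fp$. In $F_\fp C$, the element $e$ is a rational combination of primitive
idempotents. So every $F$-algebra homomorphism from $FC$ to an algebraic closure of $F_\fp$
sends $e$ to a rational number. This means that all coordinates of $e$ in the decomposition of
$FC$ into fields are rational. Hence $e=r(\xi)$ for some $\xi\in K_0(FC)\otimes\IQ$. As $r$ is
injective, $\xi$ maps to $\xi_\fp$ for every $\fp$ dividing $|C|$. We conclude that
$z^\phi_{C,s,-1}=\partial w^\phi_{C,s,0}=0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
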